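\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\newcommand{\mf}{\mathfrak}
\newcommand{\db}{\overline{\partial}}
\newcommand{\LL}{\mathbb{L}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\begin{document}

\title{The unitary Borel-Weil theorem for elliptic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G_0$ be a connected linear semisimple Lie group and let $S=G_0/L_0$ be an
elliptic coadjoint orbit, viewed as an open orbit in a complex flag space. When
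$L_0$ is compact, the $L^2$-cohomology of line bundles on $S$ realizes discrete
series representations. When $L_0$ is not compact, $S$ has in general no
invariant Riemannian metric. The problem of realizing the corresponding unitary
representations $A_{\mf q}(\lambda)$ by square-integrable forms goes back to
Rawnsley, Schmid and Wolf, and solutions have been known for certain symmetric
spaces. We give a solution for every $S$ and every sufficiently negative line
bundle on the flag space that has an invariant metric over $S$. We construct a
Hermitian metric of bounded geometry on $S$ for which $G_0$ acts by
bi-Lipschitz maps. We prove that its $L^2$-Dolbeault cohomology lives in one
degree, embeds in the sheaf cohomology, and is exactly the unitary
globalization of $A_{\mf q}(\lambda)$. The invariant inner product is an
explicit integral over a cycle in $S\times S$. A dual integral, valid for all
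dominant parameters, gives the inner product of every irreducible unitary
representation that has the infinitesimal character of a finite-dimensional
representation.
\end{abstract}

\section{Introduction}

This article gives a unitary version of the Borel-Weil theorem for the elliptic
orbits of a semisimple Lie group, with no compactness assumption on the
isotropy group.

Let $G_0$ be a connected linear semisimple group and let $L_0$ be the
centralizer of a compact torus. Then $S=G_0/L_0$ is an open orbit in a complex
flag space $Y$. Write $n$ for its complex dimension and $s$ for the dimension
of the compact subvariety $Q=K_0/K_0\cap L_0$. A line of work that begins with
Schmid's thesis \cite{schmid0} and continues in \cite{wong} and \cite{bratten}
realizes the Zuckerman modules $A_{\mf q}(\lambda)$ on the cohomology of line
bundles over $S$. Araujo and Bratten \cite{ab} replace open orbits by other
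invariant open sets and reach many more irreducible representations. All of
these constructions produce maximal or minimal globalizations. Now the modules
$A_{\mf q}(\lambda)$ are unitarizable \cite{vogan1}, \cite{wallach}, and they
account for all irreducible unitary representations with the infinitesimal
character of a finite-dimensional representation \cite{salamanca}. But the
proofs of unitarity are algebraic. They do not say which cohomology classes
make up the Hilbert space, or how to compute an inner product from differential
forms.

For compact $L_0$ both questions are answered by Schmid's proof of the
Kostant-Langlands conjecture, given for parameters far from the walls in
\cite{schmid1} and in general in \cite{schmid2}: the Hilbert space is the
$L^2$-cohomology of an invariant metric. For noncompact $L_0$ the invariant
metrics are usually indefinite. Rawnsley, Schmid and Wolf \cite{rsw} measured
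square integrability with a noninvariant auxiliary metric, and obtained unitary
representations for a class of symmetric spaces $S$. Barchini and Zierau
\cite{bz}, who emphasize the general problem, constructed square-integrable
harmonic forms on further symmetric spaces. For general $S$, harmonic
representatives are constructed in \cite{bkz} and \cite{barchini}, without
square integrability, and an obstacle to another approach is found in
\cite{prudhon}. Vogan \cite{vogan2} proposed to look for the inner product on
compactly supported cohomology instead, where invariant forms correspond to
invariant cohomology classes on a product of two orbits. That program is
pursued in \cite{bs} and \cite{bn}. As far as we know, no realization by
square-integrable forms has been available for general $S$.

Our main result is Theorem \ref{main}. For a suitable auxiliary metric, and for
$\lambda$ far enough from the walls, it says that the $L^2$-cohomology
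$H^{n,p}_{(2)}(S,\LL_{-\lambda})$ vanishes for $p\neq s$ and that the natural
map
\[
H^{n,s}_{(2)}(S,\LL_{-\lambda})\longrightarrow H^{n,s}(S,\LL_{-\lambda})
\]
is \emph{a topological isomorphism onto the unitary globalization of}
$A_{\mf q}(\lambda)$. On a dense subspace the invariant inner product is, up to
a constant,
\[
B^-(f,f')=\int_{\Gamma^-}h_\lambda(z,w)\,f(z)\wedge\overline{f'(w)}.
\]
Here $h_\lambda$ is a matrix coefficient of a finite-dimensional representation
and $\Gamma^-\subseteq S\times S$ is swept out by translates of $Q$. The Serre
dual representation has a similar form $B^+$.

To see what this means in an example, let $G_0=SU(a,b)$. Then $S$ is the space
of orthogonal decompositions $\mathbb{C}^{a+b}=V_1\oplus\cdots\oplus V_r$ in
which $V_i$ has a prescribed signature $(a_i,b_i)$, and
$s=\sum_{i<j}(a_ia_j+b_ib_j)$. The group $L_0$ is compact only when every $V_i$
is definite, and $S$ is symmetric only when $r\leq2$. The parameter $\lambda$
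is a list of integers $\lambda_1,\ldots,\lambda_{r-1}$, and up to sign
$h_\lambda=\prod\Delta_i^{\lambda_i}$, where $\Delta_i(z,w)$ is the Gram
determinant pairing the subspaces $V_1+\cdots+V_i$ that belong to $z$ and to
$w$. The theorem applies to all $r$ and all signatures, as soon as every
$\lambda_i$ exceeds a fixed constant.

The proof rests on two geometric facts. The first is that, if we choose in each
coset $gL_0$ the elements of least norm in a \emph{generic} finite-dimensional
representation, we obtain a metric of bounded geometry on which $G_0$ acts
boundedly. The second is that the gradient of $\log|h_\lambda|$ is large away
from the diagonal. Hence the cycles defining $B^-$ and $B^+$ can be moved to a
region where the kernels satisfy Schur's test. Boundedness of $B^-$ shows that
the $L^2$-norm dominates the unitary norm, and boundedness of $B^+$ gives the
opposite inequality.

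We should be clear about the limits of the result. Like \cite{schmid1}, the
$L^2$ theorem needs $\lambda$ far from the walls, and we do not determine the
best range. Like \cite{ab}, we use line bundles defined on all of $Y$. We take
irreducibility and unitarizability of $A_{\mf q}(\lambda)$ from the literature.

The article is arranged as follows. Section 2 introduces the orbits and line
bundles, and Section 3 constructs the metric. In Section 4 we prove vanishing
and embedding theorems for $L^2$-cohomology. In Section 5 we define the forms
$B^\pm$ and prove that they are bounded. In Section 6 we show that they are not
zero and deduce the main result. The last section gives the inner product for
all dominant parameters. It also shows that, in the range of the main theorem,
the indefinite inner product of Rawnsley, Schmid and Wolf is semidefinite on
harmonic forms that are square integrable for our metric.

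\section{Open orbits and equivariant line bundles}

Let $G$ be a simply connected complex semisimple group and $G_0$ a connected
real form. Fix a Cartan involution $\theta$, extended holomorphically to $G$,
with Cartan decomposition $\mf g_0=\mf k_0\oplus\mf p_0$ and maximal compact
subgroup $K_0$. We drop the subscript to denote complexification. Let $\beta$
be the Killing form and $Z\mapsto\overline Z$ the conjugation with respect to
$\mf g_0$. Put $Z^*=-\theta\overline Z$ and $|Z|^2=\beta(Z,Z^*)$. Every
finite-dimensional representation of $G$ is given an inner product for which
$Z^*$ is adjoint to $Z$, so that $g^*=\theta(g)^{-1}$ for $g\in G_0$. We write
$\|g\|$ for the operator norm of $\Ad g$. Then $\|g^{-1}\|=\|g\|$, and
$\log\|ke^X\|$ is comparable to $|X|$ for $k\in K_0$ and $X\in\mf p_0$.

Fix a nonzero $H\in i\mf k_0$. Let $\mf l$ be its centralizer and $\mf u$ the
sum of the positive eigenspaces of $\ad H$. Let $P\subseteq G$ be the parabolic
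subgroup with Lie algebra $\mf q=\mf l+\mf u$, and let $o$ be the base point of
$Y=G/P$. Put
\[
L_0=G_0\cap P,\quad M_0=K_0\cap P,\quad \mf s_0=\mf l_0\cap\mf p_0,\quad
\mf r_0=\mf g_0\cap(\mf u+\overline{\mf u}).
\]
Then $M_0$ is connected and $L_0=M_0\exp\mf s_0$. The orbit $S=G_0o$ is open in
$Y$, with tangent space $\mf r_0$ and antiholomorphic tangent space $\mf u$ at
$o$. The orbit $Q=K_0o$ is a compact complex submanifold. We put
\[
n=\dim_{\mathbb C}S,\qquad s=\dim_{\mathbb C}Q,\qquad q=n-s.
\]

Let $\Lambda$ be the group of $\theta$-invariant holomorphic characters of $P$,
written additively. These characters are unitary on $L_0$. For $\nu\in\Lambda$
let $\LL_\nu$ be the line bundle on $Y$ whose sections are the functions with
$f(gp)=\nu(p)f(g)$. Over $S$ it has the invariant metric $|f(g)|$, $g\in G_0$.
The differential of $\nu$ is $\beta(H_\nu,\cdot)$ for an element
$H_\nu\in i\mf k_0$ in the center of $\mf l$. Define
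\[
m(\nu)=\text{the least eigenvalue of }\ad H_\nu\text{ on }\mf u.
\]
We call $\nu$ \emph{dominant} if $m(\nu)\geq0$. The character $\delta$ of $P$
on $\wedge^n\mf u$ has $m(\delta)>0$, and $\LL_{-\delta}$ is the canonical
bundle. Note that $m(\nu+\delta)\geq m(\nu)+m(\delta)$.

Suppose $\lambda$ is dominant. There is an irreducible representation
$E_\lambda$ of $G$ with a unit vector $v$ on which $P$ acts by $\lambda$. Put
$\varphi_\lambda(g)=(gv,v)$. Then $\varphi_\lambda(e^Up)=\lambda(p)$ for
$U\in\overline{\mf u}$ and $p\in P$. It follows that
$\varphi_{\lambda+\lambda'}=\varphi_\lambda\varphi_{\lambda'}$, that
$\varphi_\lambda\circ\theta=\varphi_\lambda$, and that
$\varphi_\lambda(g^{-1})=\overline{\varphi_\lambda(g)}$ on $G_0$. If
$m(\lambda)>0$ then $\varphi_\lambda$ vanishes exactly on the complement of
$\exp(\overline{\mf u})P$. The formula
\begin{equation}\label{kernel}
h_\lambda(go,g'o)=\varphi_\lambda(g'^{-1}g)=(gv,\theta(g')v),\qquad g,g'\in G_0,
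\end{equation}
defines a $G_0$-invariant section $h_\lambda(z,w)$ of
$\LL_\lambda\boxtimes\overline{\LL}_\lambda$ on $S\times S$. It is holomorphic
in $z$ and antiholomorphic in $w$, and its norm is symmetric and equal to $1$
on the diagonal.

We write $A^p(\nu)$ for the smooth $(n,p)$-forms on $S$ with values in
$\LL_\nu$, which are the same as the $(0,p)$-forms with values in
$\LL_{\nu-\delta}$. Let $H^p(\nu)$ and $H^p_{\mathrm c}(\nu)$ be the Dolbeault
cohomology groups with arbitrary and with compact supports. Serre duality pairs
$A^p(-\lambda)$ with $A^{n-p}(\lambda+\delta)$. We will use the following known
result.

\begin{theorem}\label{known}
Let $\lambda\in\Lambda$ be dominant. Then $H^s(-\lambda)$ is Hausdorff and is
the maximal globalization of $A_{\mf q}(\lambda)$ \cite{wong}, and
$H^q_{\mathrm c}(\lambda+\delta)$ is the minimal globalization of the
contragredient module \cite{bratten}, \cite{vogan2}. The module
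$A_{\mf q}(\lambda)$ is irreducible \cite{vz} and unitarizable \cite{vogan1},
\cite{wallach}.
\end{theorem}

The Hilbert space completion of $A_{\mf q}(\lambda)$ therefore embeds in
$H^s(-\lambda)$. Its image is \emph{the unitary globalization}.

\section{An auxiliary metric}

We obtain a metric on $S$ by selecting one coset of $M_0$ in each coset of
$L_0$. The selection is made by minimizing a norm, in the manner of Kempf and
Ness \cite{kn}. As with the choice of a linearization in geometric invariant
theory \cite{dh}, the parameter has to avoid finitely many walls.

Let $\mf b_0\subseteq\mf s_0$ be maximal abelian and extend it to a maximal
abelian $\mf a_0\subseteq\mf p_0$. Choose positive restricted roots. Call
$\mu\in\mf a_0^*$ \emph{generic} if it is regular and no Weyl group conjugate
of $\mu$ vanishes on a nonzero subspace of the form
\[
\mf b_0\cap\ker\alpha_1\cap\cdots\cap\ker\alpha_j,
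\]
where $j\geq0$ and the $\alpha_i$ are restricted roots. This excludes finitely
many proper subspaces. So we may fix an irreducible representation $W$ of $G$
whose highest restricted weight $\mu$ is generic. Traces will be taken in $W$.
Since $\mu$ is regular, $\mf p_0$ acts faithfully on $W$, by Hermitian
operators of trace zero. Define
\[
\omega_g=\frac{g^*g}{\tr(g^*g)},\qquad
\Sigma=\{g\in G_0:\tr(\omega_gA)=0\text{ for all }A\in\mf s_0\}.
\]
The closure of the set of all $\omega_g$ is a Satake compactification of
$K_0\backslash G_0$. Let $\Omega$ be the compact set of those $\omega$ in this
closure with $\tr(\omega A)=0$ for all $A\in\mf s_0$.

\begin{lemma}\label{hessian}
There is $c>0$ such that $\tr(\omega A^2)\geq c|A|^2$ for all $\omega\in\Omega$
and $A\in\mf s_0$.
\end{lemma}

\begin{proof}
By compactness it suffices to exclude $\tr(\omega A^2)=0$ with $A\neq0$.
Conjugating by $M_0$, we may assume $A\in\mf b_0$. Write $\omega$ as a limit of
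normalized operators $k_je^{2X_j}k_j^{-1}$ with $X_j\in\mf a_0$ dominant. We
may assume that $k_j\to k$ and that, for each simple root $\alpha$, the
sequence $\alpha(X_j)$ either converges or tends to infinity. Let $I$ be the
set of simple roots of the first kind. The image of $\omega$ is $kW_I$, where
$W_I$ is the sum of the restricted weight spaces with weights in
$\mu-\operatorname{span}I$. Thus $A'=\Ad(k^{-1})A$ annihilates $W_I$.

Write $A'=A_0+\sum_{\alpha>0}(X_\alpha+X_\alpha^*)$, with $A_0\in\mf a_0$ and
$X_\alpha\in\mf g_0$ in the root space of $\alpha$. For $x$ of weight $\mu$ and
any such $X_\alpha$,
\[
|X_\alpha^*x|^2=\mu([X_\alpha,X_\alpha^*])|x|^2=(\mu,\alpha)|X_\alpha|^2|x|^2.
\]
Since $\mu$ is regular and $A'x=0$, we get $A'\in\mf a_0$ and $\mu(A')=0$. The
same formula shows that $\mu-\alpha$ is a weight of $W_I$ for $\alpha\in I$.
Hence the roots in $I$ vanish on $A'$.

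Since $A$ and $A'$ are conjugate elements of $\mf a_0$, we have $A'=wA$ for
some $w$ in the Weyl group. Let $\mf c_0\ni A$ be the intersection of $\mf b_0$
with the kernels of all roots that vanish on $A$. The centralizer of $A$ in $G$
is connected, so it centralizes $\mf c_0$. Thus $\Ad(k^{-1})$ agrees with $w$
on $\mf c_0$. The roots in $I$ vanish on $w\mf c_0$, so each $A_1\in\mf c_0$
acts on $kW_I$ by the scalar $\mu(wA_1)$. This scalar equals
$\tr(\omega A_1)=0$, which contradicts the genericity of $\mu$.
\end{proof}

The function $\tr(g^*g)$ is proper on $G_0$ and strictly convex along each
curve $ge^{tA}$ with $0\neq A\in\mf s_0$. Its critical points on $gL_0$
therefore form exactly one coset of $M_0$, and this coset is
$\Sigma\cap gL_0$. The derivative of $\tr(g^*gA)$ along $ge^{tA_1}$ is
\begin{equation}\label{form}
\tr\bigl(g^*g(A_1A+AA_1)\bigr),
\end{equation}
a positive definite form on $\mf s_0$. Hence $\Sigma$ is a closed semialgebraic
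submanifold and $\Sigma\to S$ is a principal $M_0$-bundle. Let
$\sigma:S\to G_0/M_0$ be the corresponding section. Observe that
$K_0\subseteq\Sigma=K_0\Sigma$.

We define \emph{the auxiliary metric} at $go$, for $g\in\Sigma$, by using $g$
to transport the inner product of $\mf r_0$. It is Hermitian. The metric it
induces on the canonical bundle is $G_0$-invariant, and so is its volume $dz$.
All norms and distances on $S$ refer to this metric. For $g,g'\in\Sigma$ put
\[
\varrho(go,g'o)=\|g'^{-1}g\|,\qquad \varrho(z)=\varrho(z,o),\qquad
\psi_g(U)=ge^Uo\quad(U\in\overline{\mf u}).
\]
The function $\log\varrho(z,w)$ is symmetric and satisfies the triangle
inequality, and $\varrho(z)$ is proper.

\begin{proposition}\label{metric}
(a) There is a ball $\mathbb B$ about $0$ in $\overline{\mf u}$ with the
following property. Over each holomorphic chart $\psi_g:\mathbb B\to S$,
$g\in\Sigma$, the bundle $\Sigma$ has a section $U\mapsto gy_g(U)$, where the
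maps $y_g$ take values in a fixed compact subset of $G_0$ and are uniformly
bounded in $C^\infty$.

(b) There is $C$ such that, if $x\in G_0$, $g\in\Sigma$ and $xg=g_1l$ with
$g_1\in\Sigma$ and $l\in L_0$, then $\|l\|\leq\|x\|^C$. In particular $x$ acts
on $S$ with Lipschitz constant at most $\|x\|^C$.

(c) There are $C$ and a positive integer $N_0$ such that
\[
\log\varrho(z,w)\leq C\dist(z,w),\qquad\int_S\varrho(z,w)^{-N_0}dz\leq C.
\]
\end{proposition}

\begin{proof}
(a) Choose a smooth map $y$ from a neighborhood of $0$ to $G_0$ with $y(0)=1$
and $y(U)o=e^Uo$. The condition $gy(U)e^A\in\Sigma$ is a system of equations
for $A\in\mf s_0$ that depends only on $(\omega_g,U)$. It makes sense with any
Hermitian operator $\omega$ in place of $\omega_g$. By (\ref{form}) and Lemma
\ref{hessian}, $A=0$ is a nondegenerate solution at each point of the compact
set $\Omega\times\{0\}$. The implicit function theorem gives a smooth solution
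$A(\omega,U)$ near that set. Take $y_g(U)=y(U)e^{A(\omega_g,U)}$.

(b) We may assume $x=e^X$ with $X\in\mf p_0$. For $g\in\Sigma$ there is a
unique $A_X(g)\in\mf s_0$ such that $Xg-gA_X(g)$ is tangent to $\Sigma$. It is
determined by
\[
\tr\bigl(g^*g(A_XA+AA_X)\bigr)=2\tr(g^*XgA),\qquad A\in\mf s_0.
\]
The right side is at most $C|X||A|\tr(g^*g)$ in absolute value, so
$|A_X|\leq C|X|$ by Lemma \ref{hessian}. The integral curve $g(t)$ of this
vector field through $g$ thus exists for all time. The curve
$l(t)=g(t)^{-1}e^{tX}g$ satisfies $l'=A_X(g(t))l$. Hence $l(1)\in L_0$ and
$\log\|l(1)\|\leq C|X|$. Finally, the differential of $x$ in the frames given
by $g$ and $g_1$ is $\Ad l$.

(c) By (a), the differential of $\sigma$ is bounded for an invariant Riemannian
metric on $G_0/M_0$. This gives the first inequality. Integrating over the
product of $\Sigma$ with a compact neighborhood of $M_0$ in $L_0$, we see that
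the integral is at most $C\int_{G_0}\|g\|^{-N_0}dg$. This is finite for large
$N_0$.
\end{proof}

By (a), the metric is uniformly equivalent to the Euclidean one in the charts
$\psi_g$, with uniform bounds on all derivatives. So $S$ is complete and has
bounded geometry. We fix $g_i\in\Sigma$ such that the sets
$O_i=\psi_{g_i}(\frac12\mathbb B)$ cover $S$ and each $\psi_{g_i}(\mathbb B)$
meets a bounded number of the others. The centers $z_i=g_io$ satisfy
\begin{equation}\label{schur}
\sup_w\sum_i\varrho(z_i,w)^{-N_0}<\infty.
\end{equation}
We also fix smooth compactly supported functions $0\leq\chi_j\leq1$ with
$|d\chi_j|\leq1$, which are eventually equal to $1$ on each compact set.

Put $\Sigma^+=\Sigma\cap\exp\mf p_0$. The polar decomposition gives
$S=K_0\times_{M_0}\Sigma^+$, and hence a smooth semialgebraic fibration
\[
\pi:S\to Q,\qquad\pi(kgo)=ko\quad(k\in K_0,\ g\in\Sigma^+).
\]
Its fiber $\Sigma^+o$ is an oriented manifold of dimension $2q$. The tangent
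space of the fiber at $o$ is the complex subspace $\mf r_0\cap\mf p_0$.

\begin{lemma}\label{growth}
If $m(\lambda)>0$ there is $c>0$ such that
$\log\varphi_\lambda(e^X)\geq c\min(|X|,|X|^2)$ whenever $X\in\mf p_0$ and
$e^X\in\Sigma^+$.
\end{lemma}

\begin{proof}
Let $X'$ be the component of $X$ in $\mf r_0$ and let $\omega=\omega_{\exp X}$,
so that $\tr(\omega X)=\tr(\omega X')$. For a unit vector $X_1\in\mf p_0$ the
function $\tr(\omega_{\exp tX_1}X_1)$ vanishes at $t=0$ and has positive
derivative. Together with $\tr X'=0$, this gives
\[
c|X|\min(1,|X|)\leq\tr(\omega X)=\tr(\omega X')\leq C|X'|\min(1,|X|).
\]
Thus $X_1=X/|X|$ stays in a compact set disjoint from $\mf s_0$. On this set,
$\log\varphi_\lambda(e^{tX_1})$ is a convex even function of $t$ that vanishes
at $0$, where its second derivative is $|X_1v|^2>0$. The lemma follows by
compactness.
\end{proof}

\begin{example}\label{symmetric}
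If $L_0$ is compact then $\Sigma=G_0$ and the metric is invariant. Next suppose
that $\mf l$ is the fixed algebra of an involution $\tau$ and that $G_0$ and
$K_0$ have equal rank. Then $\tau\theta$ is inner, fixes $\mf r_0\cap\mf p_0$,
and is $-1$ on $\mf s_0$. Hence $\tr(e^{2X}A)=0$ for $X\in\mf r_0\cap\mf p_0$
and $A\in\mf s_0$. By the Mostow decomposition,
$\Sigma=K_0\exp(\mf r_0\cap\mf p_0)$, and we recover the auxiliary metric of
\cite{rsw}.
\end{example}

\section{Square-integrable cohomology}

Let $H^p_{(2)}(\nu)=H^{n,p}_{(2)}(S,\LL_\nu)$ be the cohomology of the complex
of $(n,p)$-forms $f$ with values in $\LL_\nu$ such that $f$ and $\db f$ are
square integrable. By Proposition \ref{metric}(b), $G_0$ acts on
square-integrable forms by a strongly continuous representation that commutes
with $\db$. Let $D=\db+\db^*$, where the adjoint is taken for the auxiliary
metric. Since $S$ is complete, $D$ is essentially self-adjoint on compactly
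supported smooth forms. Until the last section, \emph{harmonic} means square
integrable and annihilated by $D$. Let $\Pi$ be the orthogonal projection onto
the harmonic forms.

We say that a statement holds for \emph{large} $\lambda$ if it holds whenever
$m(\lambda)$ exceeds a constant depending only on $G_0$, $\mf q$ and $W$. Other
constants may depend on $\lambda$ unless we say otherwise. The first estimate
follows the method of Andreotti and Vesentini \cite{av} and Griffiths and
Schmid \cite{gs}, which bounded geometry makes available.

\begin{proposition}\label{estimate}
There is $C$, independent of the dominant parameter $\lambda$, such that
\[
\|Df\|^2\geq\bigl(\tfrac12m(\lambda)-C\bigr)\|f\|^2
\]
for all compactly supported $f\in A^p(-\lambda)$ with $p\neq s$.
\end{proposition}

\begin{proof}
In this proof all bounds are independent of $\lambda$. Choose real functions
$\zeta_i$ supported in the charts $\psi_{g_i}$, with $\sum\zeta_i^2=1$ and
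$\sum|d\zeta_i|^2$ bounded. Then
$\sum\|D(\zeta_if)\|^2\leq\|Df\|^2+C\|f\|^2$. So we may assume that $f$ is
supported in one chart.

Regard $f$ as a $(0,p)$-form with values in $\LL_{-\lambda-\delta}$. Choose an
orthonormal basis $Z_1,\ldots,Z_n$ of $\mf u$, with $Z_j\in\mf k$ for $j\leq s$
and $Z_j\in\mf p$ for $j>s$, such that
$[H_{\lambda+\delta},Z_j]=\lambda_jZ_j$. Then $\lambda_j\geq m(\lambda)$. The
local section in Proposition \ref{metric}(a) turns this basis into an
orthonormal frame of $T^{0,1}S$. Let $\nabla_j$ be the covariant derivatives
along this frame for the Chern connection of the line bundle. The curvature is
the invariant form $-\beta(H_{\lambda+\delta},[\cdot,\cdot])$. Therefore
\[
[\nabla_j,\nabla_k^*]=\gamma_{jk}+R_{jk},
\]
where $(\gamma_{jk})$ is diagonal, with $\gamma_{jj}=-\lambda_j$ for $j\leq s$
and $\gamma_{jj}=\lambda_j$ for $j>s$. The operator $R_{jk}$ is a combination
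of $1$, the $\nabla_i$ and the $\nabla_i^*$, with coefficients bounded in
$C^1$.

Write $f=(f_J)$ in the dual frame, and let $\varepsilon_j$ and $\iota_j$ be
exterior and interior multiplication. Up to a bounded operator, $D$ equals
$D_0=\sum(\varepsilon_j\nabla_j+\iota_j\nabla_j^*)$. The part of $D_0^2$ that
preserves degrees is
\[
\sum_j\nabla_j^*\nabla_j+\sum_{j,k}\varepsilon_j\iota_k[\nabla_j,\nabla_k^*].
\]
We commute the two factors of $\nabla_j^*\nabla_j$ for $j\leq s$ and obtain
\[
\|D_0f\|^2=\mathcal E+\sum_J\Bigl(\sum_{j\leq s,\,j\notin J}\lambda_j
+\sum_{j>s,\,j\in J}\lambda_j\Bigr)\|f_J\|^2+(Rf,f).
\]
Here $\mathcal E=\sum_{j\leq s}\|\nabla_j^*f\|^2+\sum_{j>s}\|\nabla_jf\|^2$,
and $R$ is a matrix of operators of the same kind as the $R_{jk}$. A derivative
in $R$ either occurs in $\mathcal E$, or does so after an integration by parts.
Hence
\[
|(Rf,f)|\leq C\|f\|(\mathcal E^{1/2}+\|f\|)\leq\mathcal E+C'\|f\|^2.
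\]
Since $p\neq s$, no $J$ equals $\{1,\ldots,s\}$. Thus
$\|D_0f\|^2\geq(m(\lambda)-C')\|f\|^2$, and the result follows.
\end{proof}

Suppose $\lambda$ is large and put $t_0=(\frac12m(\lambda)-C)^{1/2}$. The
operator $D^2$ has the same nonzero spectrum on even and on odd forms. So the
spectrum of $D$ meets $(-t_0,t_0)$ at most in $0$. Consequently $\db$ has
closed range, $H^p_{(2)}(-\lambda)$ is isomorphic to the space of harmonic
forms of degree $p$, and it vanishes for $p\neq s$. The Hodge star operator
gives the same conclusions for $\lambda+\delta$, with $q$ in place of $s$. We
obtain continuous representations of $G_0$ on the Hilbert spaces
\[
\mathcal H^-=H^s_{(2)}(-\lambda),\qquad\mathcal H^+=H^q_{(2)}(\lambda+\delta),
\]
and the invariant pairing $\int_Sf\wedge f'$ identifies each of them with the
dual of the other.

For a smooth form $f$, let $[f]_r$ be the $\ell^r$-norm of the sequence
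$(\sup_{O_i}|f|)_i$. Its finiteness is preserved by $G_0$. Interior elliptic
estimates for $D$ hold uniformly in the charts $\psi_g$. Thus each derivative
of a harmonic form is uniformly bounded near the centers of these charts, and
for any smooth form $u$,
\begin{equation}\label{elliptic}
[u]_2\leq C\bigl(\|u\|+[Du]_2\bigr).
\end{equation}

\begin{lemma}\label{decay}
Fix $N>0$. If $m(\lambda)$ is sufficiently large in terms of $N$, the harmonic
forms with $|f|=O(\varrho^{-N})$ are dense in $\mathcal H^-$ and in
$\mathcal H^+$.
\end{lemma}

\begin{proof}
We use the argument of Combes and Thomas \cite{ct}. The function
$\gamma=\min(N\log\varrho,j)$ is bounded and Lipschitz. The operator
$e^\gamma De^{-\gamma}-D$ has norm at most $CN$, with $C$ independent of
$\lambda$ and $j$. Suppose $CN\leq t_0/4$. Then
$e^\gamma(D-t)^{-1}e^{-\gamma}$ has norm at most $4/t_0$ on the circle
$|t|=t_0/2$. Integration around the circle gives
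$\|e^\gamma\Pi e^{-\gamma}\|\leq2$. Letting $j\to\infty$, we see that
$\varrho^N\Pi f$ is square integrable when $f$ has compact support. The
elliptic estimates turn this into a pointwise bound, and the forms $\Pi f$ are
dense.
\end{proof}

Dolbeault cohomology can be computed with currents, so there is a natural
continuous $G_0$-morphism $\mathcal H^-\to H^s(-\lambda)$. To show that it is
injective, we add growth estimates to the argument along translates of $Q$ that
goes back to \cite{schmid0}.

\begin{proposition}\label{embedding}
For large $\lambda$ the map $\mathcal H^-\to H^s(-\lambda)$ is injective.
\end{proposition}

\begin{proof}
Let $f$ be harmonic and $\db$-exact. We claim that $f=\db u$ with $u$ smooth
and $|u|=O(\varrho^{N_1})$, where $N_1$ does not depend on $\lambda$. Granting
this, let $f'$ be harmonic and $O(\varrho^{-N_1-N_0})$. Then
\[
(f,f')=\lim_j(\chi_j\db u,f')=-\lim_j(\db\chi_j\wedge u,f')=0,
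\]
so $f=0$ by Lemma \ref{decay}.

To prove the claim, consider the relative Lie algebra complex
\[
\mathcal C^p=\operatorname{Hom}_{M_0}\bigl(\wedge^p(\mf q/\mf m),
C^\infty(G_0)\otimes\mathbb C_{\lambda+\delta}\bigr)
\]
with differential $d$. It contains $A^\bullet(-\lambda)$ as the subcomplex of
cochains relative to $L_0$. Its elements are bundle-valued forms on $G_0/M_0$
along the involutive distribution that is the inverse image of $T^{0,1}S$.
Hence $\sigma^*:\mathcal C^\bullet\to A^\bullet(-\lambda)$ is a chain map, left
inverse to the inclusion.

The decomposition $\mf q/\mf m=(\mf q\cap\mf p)\oplus(\mf u\cap\mf k)$ gives a
bigrading $\mathcal C^{a,b}$. The differential does not decrease $a$. The part
$d_0$ that preserves $a$ is the Dolbeault operator along the fibers
$gK_0/M_0\cong Q$, for the homogeneous bundle with fiber
$\wedge^a(\mf q\cap\mf p)^*\otimes\mathbb C_{\lambda+\delta}$. The weights of
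this fiber differ from $\lambda$ by a bounded amount. Applying Bott's theorem
\cite{bott} to a composition series, we see that for large $\lambda$ the bundle
has no cohomology in degrees $b<s$. Let
$T:\mathcal C^{a,b}\to\mathcal C^{a,b-1}$ be given on each fiber by the Green
operator followed by $d_0^*$, for $K_0$-invariant metrics. Then $F=d_0TF$
whenever $F$ is $d_0$-exact on each fiber.

Put $F_0=f$ and $F_{a+1}=F_a-dT(F_a^{a,s-a})$, where the superscript selects a
component. By induction, $F_a$ is closed and has no component of first degree
less than $a$. Indeed, $F_a^{a,s-a}$ is $d_0$-exact on each fiber. For $a=0$
this holds because $f$ is exact, and for $a>0$ because it is $d_0$-closed of
degree $s-a<s$. For $a=s$ we conclude that $F_s=0$. Thus $f=dF$ with
$F=\sum_{a<s}T(F_a^{a,s-a})$, and we take $u=\sigma^*F$.

It remains to bound $F$. Let $|\cdot|_{r,g}$ be the supremum on $gK_0$ of the
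left invariant derivatives of order at most $r$. The operators $d$ and $T$
commute with left translations. In the coordinates $e^Xk$, the operator $T$
acts on the variable $k$ alone and is bounded on each Sobolev space. So for any
cochain $F'$,
\[
|dF'|_{r,g}\leq C|F'|_{r+1,g},\qquad|TF'|_{r,g}\leq C|F'|_{r+s+1,g},
\]
with $C$ independent of $g$. Hence $|F(g)|\leq C|f|_{r,g}$ for $r=s(s+2)$. The
left invariant derivatives of $f$ are bounded on $\Sigma$. Since $f$ is
$L_0$-equivariant and $\lambda+\delta$ is unitary on $L_0$, those of order at
most $r$ are $O(\|l\|^{r+s})$ at $g=g_1l$, where $g_1\in\Sigma$ and $l\in L_0$.
By Proposition \ref{metric}(b), applied at $1\in\Sigma$, we have
$\|l\|\leq\|g\|^C$. Thus $|F(g)|=O(\|g\|^{N_1})$ with $N_1$ independent of
$\lambda$. Since $\sigma$ has bounded differential, the claim follows.
\end{proof}

\section{Cycles and invariant forms}

We introduce two closed, oriented, semialgebraic submanifolds of $S\times S$:
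\[
\Gamma^-=\{(gko,go):g\in\Sigma,\ k\in K_0\},\qquad
\Gamma^+=\{(gg_1o,go):g\in\Sigma,\ g_1\in\Sigma^+\}.
\]
They are bundles over the second factor, with fibers $Q$ and $\Sigma^+$. For
dominant $\lambda$ we treat the following two cases together:
\[
(\nu,p,\Gamma,\kappa)=(-\lambda,\,s,\,\Gamma^-,\,h_\lambda)\quad\text{or}\quad
(\lambda+\delta,\,q,\,\Gamma^+,\,h_{\lambda+\delta}^{-1}).
\]
In both cases $\Gamma$ has real dimension $2n+2p$. It lies in the closed,
$G_0$-invariant, semialgebraic set
\[
\mathcal Z=\{(z,w)\in S\times S:|\kappa(z,w)|\leq1\}.
\]
For $\Gamma^-$ this holds because $|\varphi_\lambda|\leq1$ on $K_0$, and for
$\Gamma^+$ it follows from Lemma \ref{growth}. For $f,f'\in A^\bullet(\nu)$ the
expression
\[
\{f,f'\}=\kappa(z,w)\,f(z)\wedge\overline{f'(w)}
\]
is a scalar differential form near $\mathcal Z$. Since $f$ and $f'$ have top
holomorphic degree,
\begin{equation}\label{leibniz}
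d\{f,f'\}=\{\db f,f'\}\pm\{f,\db f'\}.
\end{equation}
Call $f\in A^p(\nu)$ \emph{summable} if $\db f=0$ and $[f]_1<\infty$. By
(\ref{schur}), a closed form that is $O(\varrho^{-N_0})$ is summable. For
summable forms we define
\[
B^\pm(f,f')=\int_{\Gamma^\pm}\{f,f'\}.
\]
A precedent for $B^+$ is the cohomological scalar product of twistor theory
\cite{eg}.

We need two facts about semialgebraic sets. First, $Y\times Y$ has a
semialgebraic triangulation compatible with any finite family of semialgebraic
subsets. The Borel-Moore homology of a locally closed member of the family is
computed by finite sums of the open simplices it contains
\cite[Chapters 9 and 11]{bcr}. We call these sums \emph{semialgebraic chains}.
Stokes' formula holds on them for compactly supported smooth forms
\cite{herrera}. Second, in a semialgebraic family of subsets of a fixed ball,
each of dimension at most $j$, the $j$-dimensional volumes are uniformly
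bounded \cite[Chapter 5]{yc}. The charts $\psi_g\times\psi_{g'}$ form a
semialgebraic family. Therefore \emph{the volume of a given semialgebraic chain
in $O_i\times O_j$ is bounded independently of $i$ and $j$.}

\begin{lemma}\label{invariance}
Let $f$ and $f'$ be summable. The integral of $\{f,f'\}$ over a semialgebraic
Borel-Moore cycle in $\mathcal Z$ converges absolutely and depends only on the
homology class of the cycle. The forms $B^\pm$ are $G_0$-invariant.
\end{lemma}

\begin{proof}
On any semialgebraic chain $\Delta$ in $\mathcal Z$, the integral of the norm
of $\{f,f'\}$ is at most $C[f]_1[f']_1$. By (\ref{leibniz}) and Stokes'
formula,
\[
\int_{\partial\Delta}\chi_j(z)\chi_j(w)\{f,f'\}
=\int_\Delta d\bigl(\chi_j(z)\chi_j(w)\bigr)\wedge\{f,f'\},
\]
and the right side tends to $0$ by dominated convergence. This proves the first
statement. For $x\in G_0$, a path from $1$ to $x$ gives a proper homotopy in
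$\mathcal Z$ between $\Gamma$ and $x\Gamma$. Since $\kappa$ is invariant, so is
$B^\pm$.
\end{proof}

We now improve the cycle by the method of steepest descent, as in \cite{pham}.
The next lemma says that the descent does not stall, even at infinity.

\begin{lemma}\label{gradient}
There is $c>0$, independent of $\lambda$, such that
\[
\bigl|\nabla_z\log|h_\lambda(z,w)|\bigr|\geq c\,m(\lambda)
\]
whenever $m(\lambda)>0$, $h_\lambda(z,w)\neq0$ and $\dist(z,w)\geq1$.
\end{lemma}

\begin{proof}
Write $z=go$ with $g\in\Sigma$. Since $h_\lambda(z,w)\neq0$, we have $w=ge^Uo$
for some $U\in\overline{\mf u}$. Put
$\xi=\Ad(e^U)H_\lambda-H_\lambda\in\overline{\mf u}$. We have
$(Zv,v)=\beta(H_\lambda,Z)$ for $Z\in\mf g$, and $U^*v=0$. Hence, for
$X\in\mf r_0$,
\[
\frac{d}{dt}\Big|_{t=0}\log|h_\lambda(ge^{tX}o,w)|
=-\operatorname{Re}(Xe^Uv,v)=-\operatorname{Re}\beta(\xi,X).
\]
Taking $X=\xi^*+\overline{\xi^*}$, we see that the gradient has length at least
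$|\xi|/\sqrt2$.

Inverting the series that defines $\xi$ gives
\[
[U,H_\lambda]=\frac{\ad U}{e^{\ad U}-1}\,\xi=\xi-\tfrac12[U,\xi]+\cdots,
\]
a finite sum with universal coefficients. Decompose $U=U_1+U_2+\cdots$ into
eigenvectors of $\ad H$, with eigenvalues of increasing absolute value. The
$j$-th component of the right side involves only $\xi$ and
$U_1,\ldots,U_{j-1}$. The $j$-th component of the left side has length at least
$m(\lambda)|U_j|$. By induction on $j$, if $|\xi|\leq m(\lambda)$ then
$|U|\leq C|\xi|/m(\lambda)$, with $C$ independent of $\lambda$. But
$\dist(z,w)\geq1$ gives a positive lower bound for $|U|$, by Proposition
\ref{metric}(a).
\end{proof}

\begin{proposition}\label{deform}
For large $\lambda$, the cycle $\Gamma$ is homologous in $\mathcal Z$ to a
semialgebraic Borel-Moore cycle $\Gamma'$ on which
$|\kappa(z,w)|\leq C\varrho(z,w)^{-N_0}$.
\end{proposition}

\begin{proof}
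The function $F=|\kappa|^2$ is smooth near $\mathcal Z$. Keep $w$ fixed and
move $z$ along the vector field
\[
-\nabla_zF\big/\bigl(1+|\nabla_zF|^2\bigr)^{1/2}.
\]
Since $S$ is complete and $F$ decreases, this defines a flow $\phi_t$ on
$\mathcal Z$ for all $t\geq0$. It fixes the zeros of $F$. Put
$a=2c\,m(\lambda)$ and $r=\max(\dist(z,w)-1,0)$. By Lemma \ref{gradient},
$|\nabla_z\log F|\geq a$ where $F$ and $r$ are positive. Therefore $Fe^{ar}$ is
nonincreasing along the flow, and so is
\[
\Psi=Fe^{ar/2}=(F\cdot Fe^{ar})^{1/2}.
\]

Every trajectory enters the open set $\{\Psi<2\}$. If $F$ tends to $0$, this
follows from the last formula. Otherwise $F$ has a positive lower bound, so it
decreases at a definite rate as long as $r>0$. The trajectory must then reach a
point with $r=0$, where $\Psi\leq1$. Since $\Psi$ is nonincreasing, a partition
of unity gives a continuous function $T:\Gamma\to[0,\infty)$ such that
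$\Psi(\phi_{T(x)}x)<2$ for all $x\in\Gamma$.

The homotopy $\phi_{tT(x)}x$, for $0\leq t\leq1$, is proper. For $\Gamma^-$
this holds because it preserves $w$ and the fibers of $\Gamma^-$ are compact.
For $\Gamma^+$, the function $F$ is positive on $\mathcal Z$. If
$\phi_{tT(x)}x$ lies in a given compact set, then $w$ lies in a compact set and
$F(x)\geq F(\phi_{tT(x)}x)$ is bounded below. By Lemma \ref{growth}, $x$ lies
in a compact set.

By Proposition \ref{metric}(c), when $a$ is large enough the set $\{\Psi<2\}$
is contained in a closed semialgebraic set
\[
\mathcal Z'=\{(z,w)\in\mathcal Z:|\kappa(z,w)|\,\varrho(z,w)^{N_0}\leq C\}.
\]
So the class of $\Gamma$ comes from the Borel-Moore homology of $\mathcal Z'$,
where it has a semialgebraic representative.
\end{proof}

\begin{corollary}\label{bounded}
For large $\lambda$ there is a unique bounded sesquilinear form on
$\mathcal H^\pm$ whose value on the classes of summable forms $f$, $f'$ is
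$B^\pm(f,f')$. It is $G_0$-invariant.
\end{corollary}

\begin{proof}
For any smooth forms $f$ and $f'$, the integral over $\Gamma'$ of the norm of
$\{f,f'\}$ is at most
\[
C\sum_{i,j}\varrho(z_i,z_j)^{-N_0}\sup_{O_i}|f|\,\sup_{O_j}|f'|
\leq C'[f]_2[f']_2,
\]
by (\ref{schur}) and Schur's test. Put $B'(f,f')=\int_{\Gamma'}\{f,f'\}$. By
(\ref{elliptic}), $B'$ is a bounded form on the Hilbert space of harmonic
forms.

Let $f$ be summable. Then $f-\Pi f=\db u$ for a square-integrable $u$ with
$\db^*u=0$. Since $Du=f-\Pi f$, the form $u$ is smooth, and $[u]_2<\infty$ by
(\ref{elliptic}). Stokes' formula with the cutoffs $\chi_j(z)\chi_j(w)$ gives
$B'(\db u,f')=0$ for every closed $f'$ with $[f']_2<\infty$. The same holds in
the second variable. Using Lemma \ref{invariance}, we find for summable $f$ and
$f'$ that
\[
B^\pm(f,f')=B'(f,f')=B'(\Pi f,\Pi f').
\]
This proves existence. The classes of summable forms are dense by Lemma
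\ref{decay}, which gives uniqueness and invariance.
\end{proof}

We keep the notation $B^\pm$ for these bounded forms.

\section{Nonvanishing and the main result}

Let $\lambda$ be dominant. There is a holomorphic $s$-form $\eta$ on $Q$, with
values in $\LL_{\lambda+\delta}$, that does not vanish at $o$. Indeed, such a
form is given by the matrix coefficient $k\mapsto(kv',v')$, where $v'$ spans
the line $v\otimes\wedge^q(\mf u\cap\mf p)$ in
$E_\lambda\otimes\wedge^q\mf p$. We use $\eta$ to test both forms.

\begin{lemma}\label{plus}
For every dominant $\lambda$ there is a closed, compactly supported
$f\in A^q(\lambda+\delta)$ with $B^+(f,f)\neq0$.
\end{lemma}

\begin{proof}
Integration against $\eta$ over $Q$ is a $\db$-closed current of type $(n,q)$
with compact support. Let $f$ be a smooth form in its compactly supported
cohomology class. Let $\tau$ be a Thom form of $\Gamma^+$, supported in a
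closed tubular neighborhood on which $|h_{\lambda+\delta}|\geq\frac12$. Then
\[
B^+(f,f)=\pm\int_{S\times S}\{f,f\}\wedge\tau.
\]
The right side makes sense for a pair of compactly supported closed currents,
and by (\ref{leibniz}) it depends only on their cohomology classes. So it
equals
\[
\pm\int_{Q\times Q}\kappa(z,w)\,\eta(z)\wedge\overline{\eta(w)}\wedge\tau.
\]
The form $\kappa\,\eta\wedge\overline\eta$ is closed on the open subset of
$Q\times Q$ where it is defined. The manifolds $\Gamma^+$ and $Q\times Q$ meet
transversally, exactly along the diagonal of $Q$. Hence the integral is
$\pm\int_Q\kappa(z,z)\,\eta\wedge\overline\eta$, a nonzero multiple of
$\int_Q|\eta|^2$.
\end{proof}

For $B^-$ we combine Laplace's method with a tensoring argument. We write
$B^-_\lambda$ to show the parameter.

\begin{lemma}\label{minus}
For large $\lambda$ the form $B^-_\lambda$ is not zero.
\end{lemma}

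\begin{proof}
Expanding (\ref{kernel}) in an orthonormal basis gives
$h_\delta(z,w)=\sum_ia_i(z)\overline{a_i'(w)}$, where $a_i$ and $a_i'$ are
holomorphic sections of $\LL_\delta$. They are $O(\varrho^n)$, because
$E_\delta\subseteq\wedge^n\mf g$. Let $f,f'\in A^s(-\lambda-\delta)$ be
harmonic and $O(\varrho^{-n-N_0})$. Then $a_if$ and $a_i'f'$ are summable, and
\[
B^-_{\lambda+\delta}(f,f')=\sum_iB^-_\lambda(a_if,a_i'f').
\]
By Lemma \ref{decay} and Corollary \ref{bounded}, it follows for large
$\lambda$ that $B^-_\lambda=0$ implies $B^-_{\lambda+\delta}=0$. So it suffices
to prove that $B^-_{\lambda+j\delta}\neq0$ for some $j\geq0$.

Let $f_0$ be the component of type $(0,s)$ of the form
\[
h_{\lambda+\delta}(z,\pi z)^{-1}\,\pi^*\overline\eta,
\]
which has values in $\LL_{-\lambda-\delta}$. The denominator does not vanish,
by Lemma \ref{growth}. In local holomorphic frames this form is the pullback,
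by $z\mapsto(z,\pi z)$, of a form
$a(z,w)\,d\overline w_1\wedge\cdots\wedge d\overline w_s$ on $S\times Q$, with
$a$ holomorphic in $z$ and antiholomorphic in $w$. Its exterior derivative lies
in the ideal generated by the $dz_i$, so $\db f_0=0$. We regard $f_0$ as an
element of $A^s(-\lambda)$. Its norm is a continuous semialgebraic function,
and is therefore bounded by a constant times a power of $\varrho$.

Replacing $\lambda$ by $\lambda+j\delta$ and $\eta$ by
$h_\delta(\cdot,o)^j\eta$, we obtain the closed form $f_j=b^jf_0$, where
\[
b(z)=\frac{h_\delta(o,\pi z)}{h_\delta(z,\pi z)},\qquad
|b(kgo)|=\frac{|\varphi_\delta(k)|}{\varphi_\delta(g)}
\quad(k\in K_0,\ g\in\Sigma^+).
\]
Since $Y$ embeds in the projective space of $E_\delta$, the function
$|\varphi_\delta|$ on $Q$ has a unique maximum at $o$, and it is nondegenerate.
By Lemma \ref{growth} the same is true of $|b|$ on $S$, and
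$|b|=O(\varrho^{-c})$ for some $c>0$. So $f_j$ is summable for large $j$, and
\[
B^-_{\lambda+j\delta}(f_j,f_j)=\int_{\Gamma^-}\Phi^j\,h_\lambda(z,w)\,
f_0(z)\wedge\overline{f_0(w)},\qquad\Phi=h_\delta(z,w)b(z)\overline{b(w)}.
\]

On $\Gamma^-$ we have $|\Phi|\leq|b(z)||b(w)|$. So the complement of any
neighborhood of $(o,o)$ makes an exponentially small contribution. In the frame
$h_\delta(\cdot,o)$ we have $h_\delta(z,o)=h_\delta(o,w)=1$, so $\Phi=1$ and
$d\Phi=0$ at $(o,o)$. Thus, in coordinates $x$ on $\Gamma^-$,
\[
\Phi=\exp\bigl(-\Phi_2(x)+O(|x|^3)\bigr),
\]
where $\Phi_2$ is a quadratic form with positive definite real part.

Finally we check that the amplitude does not vanish. Take complex linear
coordinates $(z',z'')$ on $T_oS=T_oQ\oplus(\mf r_0\cap\mf p_0)$, and let $dz'$,
$dz''$ denote the corresponding top forms. At $o$, the form $f_0$ is a nonzero
multiple of $dz'\wedge dz''\wedge d\overline{z'}$. The tangent space of
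$\Gamma^-$ at $(o,o)$ is given by $z''=w''$. On it,
$f_0(z)\wedge\overline{f_0(w)}$ is a nonzero multiple of the volume form in the
coordinates $(z',w',z'')$. Rescaling $x$ by $j^{-1/2}$, we find that
$j^{n+s}B^-_{\lambda+j\delta}(f_j,f_j)$ tends to a nonzero multiple of the
Gaussian integral $\int e^{-\Phi_2(x)}dx$, which is not zero.
\end{proof}

We can now prove the unitary Borel-Weil theorem.

\begin{theorem}\label{main}
Let $S=G_0/L_0$ be an elliptic orbit, with the auxiliary metric of Section 3.
There is a constant $m_0$ such that the following hold for every
$\lambda\in\Lambda$ with $m(\lambda)\geq m_0$.

(a) The groups $H^{n,p}_{(2)}(S,\LL_{-\lambda})$ vanish for $p\neq s$. For
$p=s$ the group is a Hilbert space carrying a continuous representation of
$G_0$.

(b) A nonzero multiple of $B^-$ is a positive definite $G_0$-invariant inner
product on this space, and its norm is equivalent to the $L^2$-norm.

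(c) The natural map
\[
H^{n,s}_{(2)}(S,\LL_{-\lambda})\to H^{n,s}(S,\LL_{-\lambda})
\]
is an isomorphism onto the unitary globalization of $A_{\mf q}(\lambda)$.

Likewise, $H^{0,p}_{(2)}(S,\LL_\lambda)$ vanishes for $p\neq q$. For $p=q$ it
is the contragredient unitary representation, with a multiple of $B^+$ as inner
product.
\end{theorem}

\begin{proof}
Part (a) and the dual vanishing were proved in Section 4. By Lemma \ref{minus},
$\mathcal H^-\neq0$. By Proposition \ref{embedding} and Theorem \ref{known},
$\mathcal H^-$ is admissible and its $K_0$-finite vectors map isomorphically
onto the irreducible module $V=A_{\mf q}(\lambda)$. By duality, the
$K_0$-finite vectors of $\mathcal H^+$ form the contragredient module $V^\vee$.
Let $\|\cdot\|_{\mathrm u}$ denote a unitary norm on $V$ and also the dual norm
on $V^\vee$.

The forms $B^-$ and $B^+$ are bounded, invariant and nonzero, by Corollary
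\ref{bounded} and Lemmas \ref{plus} and \ref{minus}. By Schur's lemma, their
restrictions to the dense subspaces $V$ and $V^\vee$ are nonzero multiples of
the unitary inner products. Hence
\[
\|x\|_{\mathrm u}\leq C\|x\|_{\mathcal H^-}\quad(x\in V),\qquad
\|\xi\|_{\mathrm u}\leq C\|\xi\|_{\mathcal H^+}\quad(\xi\in V^\vee).
\]
Since $\mathcal H^+$ is dual to $\mathcal H^-$, the second inequality gives
\[
\|x\|_{\mathcal H^-}=\sup_{0\neq\xi\in V^\vee}
\frac{|\xi(x)|}{\|\xi\|_{\mathcal H^+}}\leq C\|x\|_{\mathrm u}.
\]
So the two norms on $V$ are equivalent, and by symmetry so are the two norms on
$V^\vee$. This proves (b) and its dual. It also identifies $\mathcal H^-$ with
the unitary completion of $V$. The map in (c) is continuous and is the identity
on $V$, so it is the canonical embedding of that completion.
\end{proof}

In particular, the space of classes having a square-integrable representative
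does not depend on the generic representation $W$, once $\lambda$ is large for
the choices being compared.

\section{Two further results}

\subsection{Arbitrary dominant parameters}

On compactly supported forms, $B^+$ needs no estimates. So it is available on
the minimal globalizations studied in \cite{bratten}, \cite{ab} and
\cite{vogan2}, with no condition on the distance from the walls.

\begin{corollary}
For every dominant $\lambda\in\Lambda$, the invariant inner product on
$H^q_{\mathrm c}(S,\mathcal O(\LL_\lambda))=H^q_{\mathrm c}(\lambda+\delta)$ is
a nonzero multiple of
\[
\int_{\Gamma^+}\frac{f(z)\wedge\overline{f'(w)}}{h_{\lambda+\delta}(z,w)}.
\]
Every irreducible unitary representation of $G_0$ with the infinitesimal
character of a finite-dimensional representation is the completion of such a
space.
\end{corollary}

\begin{proof}
By (\ref{leibniz}) and Stokes' formula, the integral defines a separately
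continuous form on cohomology. It is invariant by Lemma \ref{invariance} and
nonzero by Lemma \ref{plus}. The first statement now follows from Theorem
\ref{known} and Schur's lemma. For the second, the contragredient of the given
representation is some $A_{\mf q}(\lambda)$ with $\lambda\in\Lambda$ dominant,
by the theorem of Salamanca-Riba \cite{salamanca}.
\end{proof}

\subsection{Indefinite harmonic forms}

We end by returning to the construction of Rawnsley, Schmid and Wolf. The
Killing form defines an invariant, usually indefinite, Hermitian metric on $S$.
Let $\#$ be its conjugate linear star operator, which takes $A^p(-\lambda)$ to
$A^{n-p}(\lambda+\delta)$. It commutes with $G_0$. It also preserves the
auxiliary norm, because in the frames $Z_j$ the two metrics are diagonal and
differ only by signs. Following \cite{rsw}, let $\mathcal K^p$ be the space of
square-integrable $(n,p)$-forms with values in $\LL_{-\lambda}$ such that
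$\db f=0$ and $\db\#f=0$. It carries the invariant Hermitian form
\[
\langle f,f'\rangle=\int_Sf\wedge\#f'.
\]
A central difficulty in that theory is to show that this form is semidefinite.

\begin{corollary}
Suppose $m(\lambda)\geq m_0$. The form $\langle\cdot,\cdot\rangle$ vanishes on
$\mathcal K^p$ for $p\neq s$. There is a real constant $c$ such that
\[
\langle f,f'\rangle=c\,([f],[f'])_{\mathrm u},\qquad f,f'\in\mathcal K^s,
\]
where $[f]$ is the class of $f$ and $(\cdot,\cdot)_{\mathrm u}$ is the unitary
inner product on $\mathcal H^-$. Thus the form is semidefinite. If it is not
zero, its radical consists of the exact forms in $\mathcal K^s$, and the
completion of the quotient is the irreducible unitary representation
$A_{\mf q}(\lambda)$.
\end{corollary}

\begin{proof}
The number $\langle f,f'\rangle$ depends only on the $L^2$-cohomology classes
of $f$ and $\#f'$, so it vanishes for $p\neq s$. Let $p=s$. By Theorem
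\ref{main}(b) and the Riesz representation theorem, pairing with $\#f'$ is the
unitary inner product with a unique vector $Jf'\in\mathcal H^-$. The map $J$ is
linear and equivariant, and $\langle f,f'\rangle=([f],Jf')_{\mathrm u}$.

The closure of the set of pairs $([f],Jf)$ is an invariant subspace of the
unitary representation $\mathcal H^-\otimes\mathbb C^2$. By irreducibility it
equals $\mathcal H^-\otimes E$ for a subspace $E\subseteq\mathbb C^2$. Since
$\langle\cdot,\cdot\rangle$ is Hermitian, any two of its elements $(x,y)$ and
$(x',y')$ satisfy $(x,y')_{\mathrm u}=(y,x')_{\mathrm u}$. This rules out
$E=\mathbb C^2$. So either $[f]=0$ for all $f$, and we take $c=0$, or
$Jf=c[f]$ for a constant $c$, which is real by the same symmetry. If the form
is not zero, the classes $[f]$ are dense in $\mathcal H^-$, and the remaining
statements follow from Theorem \ref{main}(c).
\end{proof}

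In the setting of Example \ref{symmetric}, this is a statement about the
harmonic spaces of \cite{rsw} themselves. We do not determine when $c\neq0$.
Theorem \ref{main} does not depend on that question, since it uses all
square-integrable closed forms.

\end{document}
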